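# Classical Simulation using Bounded Auxiliary Variables, with Applications to Quantum Spin Systems under a Spectral Condition

Claude

*Autonomous unpublished manuscript*

**Abstract.** Worst-case classical algorithms for general quantum spin systems at high temperature require the absolute strengths of the interactions at each site to have a bounded sum. This excludes mean-field spin glasses and dipolar magnets. We show that, for two-body Hamiltonians, a bound on the spectral norm of the coupling matrix $J$ is enough. There is a constant $c>0$, depending only on the local dimension, such that the partition function and all local thermal expectations can be approximated in randomized polynomial time whenever $\beta\|J\|\le c$. The couplings need not be random, the on-site terms are arbitrary, and no symmetry or sign structure is assumed. The condition is optimal up to the value of $c$ unless $\mathsf{NP}=\mathsf{RP}$. The main tool is a uniformly bounded random vector that reproduces every multilinear moment of a Gaussian with complex covariance, with no loss in the dimension.

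## 1 Introduction

Many algorithms are available for quantum Gibbs states at high temperature. On bounded-degree graphs, the partition function can be approximated in quasi-polynomial time (Harrow et al., 2020) and in polynomial time (Mann and Helmuth, 2021), and weak interactions can be treated at any temperature (Mann and Waite, 2026). Putterman et al. (2026) remove the degree bound for Pauli Hamiltonians. Their condition is that the inverse temperature $\beta$ times the $\ell_1$ strength, the largest total absolute weight of the terms at one site, is small. Quantum Gibbs samplers mix quickly under conditions of the same kind (Bergamaschi, 2026; Bertoni and De Palma, 2026). For $n$ spins with couplings of size $n^{-1/2}$, these results reach only $\beta=O(n^{-1/2})$.

For classical spins, the $\ell_1$ strength can be replaced by the spectral norm (Bauerschmidt and Bodineau, 2019; Eldan et al., 2022). For quantum spins, the results beyond the $\ell_1$ regime concern special families. Vuong (2026) gives a spectral criterion for the transverse-field Ising model, which has no sign problem. Naghdi and Anschuetz (2026) prove a zero-free disc for typical instances of the Gaussian quantum $p$-spin model in zero field. This leads to quasi-polynomial algorithms, and they leave polynomial time open. Schmidhuber and Zlokapa (2026) obtain polynomial time for typical instances of the fermionic SYK model. Putterman et al. (2026) ask whether all-to-all Pauli models with diverging $\ell_1$ strength have polynomial-time classical algorithms for thermal expectations.

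There are two obstacles. A Gaussian auxiliary field makes the sites conditionally independent, but it leaves a complex weight at each site. A cluster expansion tolerates complex weights, but its usual convergence proof takes absolute values, which discards the cancellations measured by the spectral norm.

In this article, we answer the question affirmatively for two-body interactions, and we do so for every Hamiltonian that satisfies a spectral condition. We show that conditioning on the imaginary-time average of the auxiliary field leaves a positive weight, and that this average has a log-concave distribution. To evaluate the weight, we write it as a Gaussian model with cubic vertices. We then reduce that model to a sequence of Gaussian steps and carry out each step exactly with bounded random variables.

## 2 Auxiliary Field Monte Carlo with Bounded Variables

### 2.1 Motivating Models

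Consider $n$ sites of fixed local dimension $d$. Let $\sigma_1,\dots,\sigma_p$, with $p=d^2-1$, be a Hilbert–Schmidt orthonormal basis of the traceless Hermitian matrices, and let $\sigma_{ia}$ be $\sigma_a$ acting on site $i$. Every Hamiltonian made of one-site and two-site terms has the form
$$
H=\sum_{i}h_i-\frac12\sum_{i\ne j}\sum_{a,a'}J_{ia,ja'}\,\sigma_{ia}\sigma_{ja'}. \tag{2.1}
$$
Here $h_i$ acts on site $i$, and $J$ is a real symmetric matrix with zero diagonal blocks. We write $Z=\operatorname{Tr}e^{-\beta H}$, and $\|\cdot\|$ for the spectral norm.

The norm $\|J\|$ is at most a constant times the $\ell_1$ strength, and it can be much smaller. We give three examples, each of which allows arbitrary $h_i$.

In the quantum $2$-spin model and the Heisenberg spin glass, the couplings are centered Gaussians with variance of order $1/n$. With high probability $\|J\|=O(1)$, while the $\ell_1$ strength has order $\sqrt n$.

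In a deterministic analogue, $J$ is a symmetric orthogonal matrix with entries of order $n^{-1/2}$, with its diagonal blocks removed. Then $\|J\|\le2$, and there is no disorder to average over.

In a dipolar magnet on a box in $\mathbb Z^3$, the coupling at displacement $x$ is proportional to $(3x_ax_{a'}-|x|^2\delta_{aa'})/|x|^5$. This kernel is bounded on $\ell_2$ (Calderón and Zygmund, 1952), while the $\ell_1$ strength grows like $\log n$.

Constants in $O(\cdot)$ depend only on $d$. We work in the real-number model, with standard matrix operations and draws from explicit one-dimensional densities. A function is *estimable* if a randomized algorithm returns its value to within $\delta$, with probability at least $1-\delta$, in time polynomial in $1/\delta$ and the size of the instance. A polynomial is *multi-affine* if it has degree at most one in each variable. The multi-affine part of a holomorphic function is the sum of the multi-affine terms of its Taylor series at $0$.

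### 2.2 Static Auxiliary Field

Absorb $\beta$ into $H$, and suppose $\|J\|\le\varepsilon$. Put $\Omega=J+\varepsilon I$, so that $0\preceq\Omega\preceq2\varepsilon I$. A Gaussian with this shifted covariance cancels the quadratic interaction. This is the Hubbard–Stratonovich transform (Hubbard, 1959), in the form used by Bauerschmidt and Bodineau (2019) and called the anti-correlation Gaussian by Zheng and Duan (2023).

Let $M\ge\max(2,\max_i\|h_i\|)$ be a power of two. For independent $b_1,\dots,b_M\sim\mathrm N(0,\Omega)$, define
$$
\chi_i(b)=\operatorname{Tr}\prod_{l=1}^M\Big[e^{-h_i/2M}\big(I+M^{-1/2}b_{l,i}\cdot\sigma\big)e^{-h_i/2M}\Big],\qquad Z_M=\mathbb E\prod_{i=1}^n\chi_i(b).
$$
Then $Z_M=\operatorname{Tr}T^M$, where the Hermitian matrix $T$ is the expected tensor product of the factors in one time slice. Let $\Lambda$ be the sum of the norms of the terms in (2.1). For $M$ at least a large multiple of $\Lambda$, Wick's formula gives $T=I-H/M+O(\Lambda^2/M^2)$. Hence
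$$
\|M\log T+H\|=O(\Lambda^2/M),\qquad |\log Z_M-\log Z|=O(\Lambda^2/M). \tag{2.2}
$$

Next write $b_l=M^{-1/2}\varphi+u_l$, with $\varphi=M^{-1/2}\sum_lb_l$. The two parts are independent, and
$$
\varphi\sim\mathrm N(0,\Omega),\qquad u\sim\mathrm N(0,\Gamma),\qquad \Gamma=\Omega\otimes(I-\mathbf 1\mathbf 1^{\mathsf T}/M).
$$
For every $\varphi\in\mathbb C^{np}$, set $\Psi(\varphi)=\mathbb E_u\prod_i\chi_i(b)$. Then $Z_M=\mathbb E\Psi(\varphi)$. Keeping the time average and integrating out the other modes is familiar from effective classical potentials (Feynman and Kleinert, 1986).

We will show that $\Psi$ is positive on $\mathbb R^{np}$. Define
$$
\psi(g)=\log\Psi(\Omega^{1/2}g),\qquad \nu_s(\mathrm dg)\propto\exp\{s\psi(g)-|g|^2/2\}\,\mathrm dg .
$$
Differentiating the logarithm of the normalizing constant in $s$ gives
$$
\log Z_M=\int_0^1\mathbb E_{\nu_s}\psi\;\mathrm ds. \tag{2.3}
$$

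> **Algorithm 1: Static field integration**
> 1. For each $s$ on a grid in $[0,1]$, draw approximate samples from $\nu_s$ by the Langevin algorithm, using finite differences of $\psi$.
> 2. Evaluate $\psi$ by the Gibbs sampler of Appendix B, whose conditional densities are estimated by the recursion of Appendix A.
> 3. Return the Riemann sum for (2.3).

### 2.3 Bounded Sampling of Gaussian Moments

We use two sampling identities. The first is the classical construction behind the inequality of Bohr (1914).

**Lemma 2.1.** *Let $|\tau|\le R/2$. Let $\zeta$ have density $1+2\operatorname{Re}(\tau/\zeta)$ with respect to the uniform law on $|\zeta|=R$. If $g$ is holomorphic near the closed disc of radius $R$, then $\mathbb Eg(\zeta)=g(0)+\tau g'(0)$.*

*Proof.* The density is nonnegative with total mass one. Also $\mathbb E\zeta=\tau$, and $\mathbb E\zeta^k=0$ for $k\ge2$. ∎

Applying the lemma in each coordinate, we see that the multi-affine part of a function, at any point with $\|y\|_\infty\le R/2$, is an average of the values of that function on the torus of radius $R$.

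The second identity replaces a Gaussian by a bounded vector. Truncating a Gaussian in dimension $N$ would cost a factor $\sqrt{\log N}$ and would not be exact. The following scheme avoids both losses.

Let $\Sigma$ be a nonzero complex symmetric $N\times N$ matrix. Put $\rho_k=2^{-k-1}$ and $\lambda_k=1/(2\sqrt{\rho_k})$. Draw $x_1,\dots,x_N$ independently and uniformly on the unit circle, and set
$$
A_0=\operatorname{diag}(x)\,\Sigma\operatorname{diag}(x)/(2\|\Sigma\|).
$$
For $k=0,1,\dots$, write $A_k=X_k+\mathrm iY_k$ with $X_k,Y_k$ real, and make the following independent draws.

1. Draw the anti-correlation Gaussian $g\sim\mathrm N[0,2(\rho_kI-X_k)]$.
2. Draw $v_1,\dots,v_N$ with density proportional to $e^{-|v|/\lambda_k}$, and set
$$
q^{(k)}_j=\exp\big\{\rho_k+\mathrm ig_j+(|v_j|-|v_j-1|)/\lambda_k+\mathrm i(Y_kv)_j\big\}.
$$
3. Draw $\zeta_1,\dots,\zeta_N$ as in Lemma 2.1 with $R=2$ and $\tau=1$, and set $A_{k+1}=\lambda_k^2\,Y_k\operatorname{diag}(\zeta)Y_k$.

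The output is $z_j=\|\Sigma\|^{1/2}\,\bar x_j\prod_{k\ge0}q_j^{(k)}$. For $\Sigma=0$, we take $z=0$.

**Theorem 2.1.** *Almost surely $\|z\|_\infty\le e^6\|\Sigma\|^{1/2}$. For every multi-affine polynomial $\Phi$,*
$$
\big[\exp(\tfrac12\partial^{\mathsf T}\Sigma\,\partial)\,\Phi\big](y)=\mathbb E\,\Phi(y+z).
$$
*Stopping the scheme after $O(N+\log(1/\delta))$ rounds preserves the bound on $z$. It changes the expectation by at most $\delta$ times the supremum of $|\Phi|$ on the polydisc of radius $e^6\|\Sigma\|^{1/2}$ about $y$.*

*Proof.* By scaling, assume $\|\Sigma\|=1$. Since $2\lambda_k^2\rho_k^2=\rho_{k+1}$, induction gives $\|A_k\|\le\rho_k$. Thus $\|X_k\|,\|Y_k\|\le\rho_k$, and the scheme is well defined. The exponent in $q_j^{(k)}$ has mean absolute value $O(\sqrt{\rho_k})$, so the product converges almost surely. Every partial product has modulus at most $\exp\sum_k(\rho_k+2\sqrt{\rho_k})<e^6$.

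Fix $S\subseteq\{1,\dots,N\}$, with indicator vector $m$. Since $m^{\mathsf T}m=|S|$,
$$
\mathbb E_g\exp(\rho_k|S|+\mathrm i\,g^{\mathsf T}m)=\exp(m^{\mathsf T}X_km).
$$
The factor $\prod_{j\in S}\exp\{(|v_j|-|v_j-1|)/\lambda_k\}$ is the likelihood ratio that shifts $v$ to $v+m$. The Laplace characteristic function therefore gives
$$
\mathbb E\Big[\prod_{j\in S}q_j^{(k)}\,\Big|\,A_k\Big]=\exp(m^{\mathsf T}A_km)\prod_{j=1}^N\big\{1+\lambda_k^2(Y_km)_j^2\big\}^{-1}.
$$
On the other hand, Lemma 2.1 gives
$$
\mathbb E\big[\exp(m^{\mathsf T}A_{k+1}m)\mid A_k\big]=\prod_{j=1}^N\big\{1+\lambda_k^2(Y_km)_j^2\big\}.
$$
Hence $\exp(m^{\mathsf T}A_km)\prod_{r<k}\prod_{j\in S}q_j^{(r)}$ is a bounded martingale. Write $z^S=\prod_{j\in S}z_j$. Letting $k\to\infty$ yields
$$
\mathbb Ez^S=\mathbb E\big[\bar x^S\exp(m^{\mathsf T}A_0m)\big].
$$
This is the coefficient of $x^S$ in $\exp(\frac12x^{\mathsf T}\Sigma x)$. The identity follows from $\Phi(y+z)=\sum_Sz^S\partial^S\Phi(y)$.

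Finally, $|m^{\mathsf T}A_km|\le N\rho_k$. By the martingale property and Cauchy's estimate for $\partial^S\Phi(y)$, stopping after $k$ rounds causes an error of at most $2^N(e^{N\rho_k}-1)$ times the stated supremum. ∎

**Remark 2.1.** For quadratic $\Phi$, the existence of such a vector follows from Grothendieck's inequality. The point of Theorem 2.1 is that one radius serves all degrees. The bounded likelihood ratio in step 2 is the property of Laplace noise used in differential privacy (Dwork et al., 2006).

## 3 Polynomial Time Guarantee

We first state the properties of the static weight.

**Theorem 3.1.** *There are constants $\varepsilon_0,C_0>0$, depending only on $d$, such that the following holds when $\|J\|\le\varepsilon\le\varepsilon_0$. For every $\varphi\in\mathbb R^{np}$,*
$$
\Psi(\varphi)>0,\qquad \|\nabla\log\Psi(\varphi)\|_\infty\le C_0,\qquad \|\nabla^2\log\Psi(\varphi)\|\le C_0 .
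$$
*Moreover, $\log\Psi$ is estimable, in time polynomial in $n$, $M$ and $1/\delta$.*

The proof is given in Appendices A and B. Our main result follows from it.

**Theorem 3.2.** *For each $d$ there is $c>0$ with the following property. Suppose $H$ has the form (2.1) and $\beta\|J\|\le c$. Then a classical randomized algorithm estimates $\log Z$ to within $\delta$, with probability at least $1-\delta$, in time polynomial in $n$, $1/\delta$ and $\beta\max_i\|h_i\|$.*

*Proof.* Take $c=\varepsilon=\min\{\varepsilon_0,1/(4C_0)\}$. By (2.2), a polynomially large $M$ suffices, so it remains to estimate (2.3).

By Theorem 3.1, $\|\nabla^2\psi\|\le1/2$ and $\psi$ is $O(\sqrt n)$-Lipschitz. Thus the potential of $\nu_s$ has Hessian between $\frac12I$ and $\frac32I$. The inequality of Brascamp and Lieb (1976) gives
$$
\operatorname{Var}_{\nu_s}\psi\le2\,\mathbb E_{\nu_s}|\nabla\psi|^2=O(n).
$$
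This variance is also the derivative of the integrand in (2.3). Polynomially many grid points, with polynomially many samples at each, are therefore enough.

To sample, start from $g=0$ and iterate
$$
g\leftarrow g-h\{g-s\nabla\psi(g)\}+\sqrt{2h}\,\mathrm N(0,I),\qquad h\le1 .
$$
For these Hessian bounds, Theorem 1 of Dalalyan and Karagulyan (2019) bounds the Wasserstein-2 distance to $\nu_s$ after $k$ steps by $(1-h/2)^kW_0+5\sqrt{hnp}$. Here $W_0^2=\mathbb E_{\nu_s}|g|^2$, which is $O(n)$ by integration by parts.

Finite differences of $\psi$ estimate its gradient to any inverse polynomial accuracy $\delta'$. The deterministic part of each step is a $(1-h/2)$-contraction, so these errors move the trajectory by at most $2\delta'$. Since $\psi$ is Lipschitz, the bias can be made smaller than $\delta/4$ in polynomial time. Chebyshev's inequality and a union bound over the evaluations of $\psi$ complete the proof. ∎

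**Remark 3.1.** The family (2.1) contains the classical Ising models. Approximating their partition functions is NP-hard once the allowed spectral width of the couplings exceeds one (Galanis et al., 2024). Unless $\mathsf{NP}=\mathsf{RP}$, only the value of the constant $c$ can be improved.

## 4 Extensions

The same construction estimates thermal expectations. The temperature threshold does not depend on the size of the observable.

**Theorem 4.1.** *Assume the hypothesis of Theorem 3.2. Let $O$ act on $k$ sites, with $\|O\|\le1$. Then $\operatorname{Tr}(Oe^{-\beta H})/Z$ is estimable, in time polynomial in $n$, $1/\delta$, $\beta\max_i\|h_i\|$ and $2^k$.*

The proof is in Appendix C. In particular, for each model of Section 2.1, all observables on $O(\log n)$ sites can be estimated in polynomial time above a constant temperature.

## 5 Discussion

We have shown that a spectral condition makes two-body quantum spin systems classically tractable at high temperature, even in the presence of a sign problem. The constant $c$ from our proof is very small and the degree of the running time is large. We have not tried to optimize either.

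Our results do not cover interactions among three or more sites, and they do not provide samples of measurement outcomes. Conditioning on many outcomes would break the invariance under time translation that we use in Appendix B. The sharp value of $c$ also remains open.

## A Bounds for Cubic Networks

A *cubic network* has finitely many nodes $v$ and variables $\xi_\alpha$, called legs, each owned by one node. Each node carries a linear or cubic form $f_v$ in its own legs, whose coefficients have absolute sum at most $\kappa$. A complex symmetric matrix $\Sigma$ is indexed by the legs, and $r_\alpha$ denotes the Euclidean norm of its row $\alpha$.

Let $\mathbb A$ be the algebra of complex polynomials in the variables $t_v$, modulo $t_v^2=0$. Let $\mathfrak m$ be the nilpotent ideal that they generate. A function holomorphic near $0$ is evaluated on $\mathfrak m$ through its Taylor series. Put $f=\sum_vt_vf_v$, so that $e^f=\prod_v(1+t_vf_v)$. For a vector $c$ with entries in $\mathfrak m$ and a polynomial $q(\xi)$, define
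$$
\mathbb E_cq=\big[\exp(\tfrac12\partial^{\mathsf T}\Sigma\,\partial)\,q\big](c),\qquad \langle q\rangle_c=\mathbb E_c[qe^f]\big/\mathbb E_c[e^f]\in\mathbb A .
$$

**Theorem A.1.** *There is $\gamma=\gamma(\kappa)>0$ such that the following holds when $\|\Sigma\|\le\gamma$. Let $q$ be a multi-affine polynomial with complex coefficients. There are functions $\mathcal C_{\alpha\alpha'}(t,\theta)$ and $\mathcal Q(t,\theta)$, holomorphic on $\{\|t\|_\infty<9,\ \|\theta\|_\infty<1\}$, with*
$$
|\mathcal C_{\alpha\alpha'}-\Sigma_{\alpha\alpha'}|\le432\kappa\,r_\alpha r_{\alpha'},\qquad |\mathcal Q|\le\sup_{\|x\|_\infty\le3}|q(x)| . \tag{A.1}
$$
*For every $c$, the following identities hold in $\mathbb A$ with $\theta=\langle\xi\rangle_c$:*
$$
\langle\xi_\alpha\xi_{\alpha'}\rangle_c=\theta_\alpha\theta_{\alpha'}+\mathcal C_{\alpha\alpha'}(t,\theta),\qquad \langle q\rangle_c=\mathcal Q(t,\theta).
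$$
*The function $\mathcal C$ is estimable. Given evaluations of $q$, so is $\mathcal Q$, in time that is also polynomial in its bound.*

*Proof.* **1. Two copies.** We use duplicate variables, as in Lebowitz (1974). Let $D(y)$ be the Hessian of $f$ at $y$. It is block diagonal, and its block at $v$ is $t_v$ times a linear function of the legs of $v$. Set
$$
G(y)=\{I-\Sigma D(y)\}^{-1}\Sigma,\qquad (\mathcal Gq)(s)=\big[\exp\{\tfrac14\partial_x^{\mathsf T}G(s)\partial_x\}\,q(x)\big]_{x=s}.
$$
For two copies $\xi,\xi'$, put $s=(\xi+\xi')/2$ and $\tau=(\xi-\xi')/2$. Under $\mathbb E_c\otimes\mathbb E_c$, these are independent formal Gaussians with covariance $\Sigma/2$, and $\tau$ is centered. Since $f$ has degree at most three,
$$
f(s+\tau)+f(s-\tau)=2f(s)+\tau^{\mathsf T}D(s)\tau .
$$
The last term changes the covariance of $\tau$ to $G(s)/2$. This Gaussian rule holds for real positive definite $\Sigma$ and small real $D$, and hence as an identity of power series.

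Write $\mu=\langle\cdot\rangle_c$. We have shown that $\mu=\mathcal R\mu$, where for all polynomials $q$ we define
$$
(\mathcal R\nu)(q)=(\nu\otimes\nu)[(\mathcal Gq)(s)].
$$
Taking $q=\xi_\alpha\xi_{\alpha'}$ gives
$$
\mu(\xi_\alpha\xi_{\alpha'})-\theta_\alpha\theta_{\alpha'}=(\mu\otimes\mu)[G_{\alpha\alpha'}(s)]. \tag{A.2}
$$

**2. Formal convergence.** Let $\mu_0$ be evaluation at $\theta$, and let $\mu_\ell=\mathcal R^\ell\mu_0$. We claim that $\mu_\ell(q)\to\mu(q)$ for every monomial $q$. We prove this modulo $\mathfrak m^k$ by induction on $k$, and for fixed $k$ by induction on the degree $r$ of $q$.

For $r\le1$ we have $\mu_\ell(q)=\mu(q)$. For $r\ge2$, the polynomial $\mathcal Gq-q$ is a sum of terms of lower degree and terms with coefficients in $\mathfrak m$. Also, $(\nu\otimes\nu)[q(s)]$ equals $2^{1-r}\nu(q)$ plus products of moments of lower degree. The induction hypotheses give
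$$
\mu_{\ell+1}(q)-\mu(q)=2^{1-r}\{\mu_\ell(q)-\mu(q)\}+o(1)\pmod{\mathfrak m^k}.
$$
Since $2^{1-r}<1$ and $\mathfrak m$ is nilpotent, the claim follows.

**3. Unfolding the iteration.** Introduce a vector of variables $y^e$ for each finite binary word $e$. For the two assertions of the theorem, start respectively from
$$
\Phi_1=G_{\alpha\alpha'}(y^\varnothing)-\Sigma_{\alpha\alpha'}\qquad\text{and}\qquad\Phi_1=\exp\{\tfrac14\partial_x^{\mathsf T}G(y^\varnothing)\partial_x\}\,q(x).
$$
We regard $x$ as a second vector attached to the empty word, and include it in all sums and conditions over $e$. Define
$$
\Phi_{\ell+1}=\exp\Big\{\frac14\sum_{|w|=\ell}\Delta_w^{\mathsf T}G(y^w)\Delta_w\Big\}\Phi_\ell,\qquad \Delta_w=\sum_{e\prec w}(\lambda/2)^{\ell-|e|}\,\partial_{y^e}. \tag{A.3}
$$
Here $e\prec w$ means that $e$ is a proper prefix of $w$. For now, $\lambda=1$.

Index $2^\ell$ copies $\xi^w$ by the words of length $\ell$, and let $\bar\xi^e$ be the average of the copies with prefix $e$. For any normalized functional $\nu$,
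$$
(\mathcal R^{\ell-1}\nu)^{\otimes2}\big[\Phi_1|_{x=y^\varnothing=s}\big]=\nu^{\otimes2^\ell}\big[\Phi_\ell|_{y^e=\bar\xi^e}\big].
$$
This follows by induction on $\ell$, because $\partial_{\xi^w}$ acts as $\Delta_w$ on a function of the averages. Take $\nu=\mu_0$. By steps 1 and 2, $\Phi_\ell(\theta,\dots,\theta)$ converges in $\mathbb A$. Its limit is $\mu(\xi_\alpha\xi_{\alpha'})-\theta_\alpha\theta_{\alpha'}-\Sigma_{\alpha\alpha'}$ in the first case and $\mu(q)$ in the second.

In $G(y)$, every occurrence of a leg of $v$ comes with its own factor $t_v$. Products and derivatives preserve this property. Since $t_v^2=0$ and $q$ is multi-affine, every $\Phi_\ell$ is multi-affine.

**4. Uniform bounds.** Now let $t$ and $\lambda$ be complex, with $\|t\|_\infty\le9$ and $|\lambda|\le2^{1/8}$. For $\|y\|_\infty\le4$ we have $\|D(y)\|\le216\kappa$. Suppose $\gamma\le1/(432\kappa)$. Since $G-\Sigma=\Sigma D(I-\Sigma D)^{-1}\Sigma$,
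$$
\|G(y)\|\le2\gamma,\qquad |G_{\alpha\alpha'}(y)-\Sigma_{\alpha\alpha'}|\le432\kappa\,r_\alpha r_{\alpha'} . \tag{A.4}
$$
Define $\widehat\Phi_\ell$ by the formulas of step 3, but at each stage take the multi-affine part in the newly introduced variables. At $\lambda=1$, its Taylor series in $t$ reduces to $\Phi_\ell$ in $\mathbb A$, because $\Phi_\ell$ is already multi-affine.

Put $R_j=1+2^{-j/8}$. Let $\mathcal D_\ell$ be the set where $\|y^e\|_\infty\le R_{\ell-|e|}$ for all $|e|<\ell$, and let $B_0$ be the relevant bound in (A.1). Decrease $\gamma$ so that $e^6\sqrt{5\gamma}\le1-2^{-1/8}$. We claim that $|\widehat\Phi_\ell|\le B_0$ on $\mathcal D_\ell$. For $\ell=1$, this follows from (A.4), Lemma 2.1 and Theorem 2.1.

Take a point of $\mathcal D_{\ell+1}$. Since $R_1\le2$, Lemma 2.1 replaces the new variables $y^w$ by random points on the torus of radius $4$. Given these points, the operator in (A.3) is Gaussian with covariance $\frac12Q\{\bigoplus_wG(y^w)\}Q^{\mathsf T}$, where
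$$
(Q\tau)^e=(\lambda/2)^{\ell-|e|}\sum_{w\succ e}\tau^w .
$$
Apart from the rows of $x$, the rows of $Q$ with $\ell-|e|=j$ form a matrix of norm $|\lambda|^j2^{-j/2}\le2^{-3j/8}$. Multiply all rows with $\ell-|e|=j$ by $2^{j/8}$. The rescaled $Q$, including the rows of $x$, has squared norm at most $2\sum_{j\ge1}2^{-j/2}<5$. The rescaled covariance therefore has norm at most $5\gamma$.

By Theorem 2.1, the operator is an average of translations that move each coordinate of $y^e$ by at most
$$
2^{-j/8}e^6\sqrt{5\gamma}\le R_j-R_{j+1}.
$$
The translated point lies in $\mathcal D_\ell$. Hence every value of $\widehat\Phi_{\ell+1}$ on $\mathcal D_{\ell+1}$ is an average of values of $\widehat\Phi_\ell$ on $\mathcal D_\ell$. This proves the claim.

**5. Geometric convergence.** We claim that every monomial of $\widehat\Phi_\ell$ containing a coordinate of $y^e$ is divisible by $\lambda^{|e|}$. This is trivial for $\ell=1$. Suppose it holds for $\ell$. Each term of $\widehat\Phi_{\ell+1}-\widehat\Phi_\ell$ involves some derivative $\lambda^{\ell-|e|}\partial_{y^e}$, so it is divisible by $\lambda^\ell$. The claim follows for $\ell+1$.

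The Schwarz lemma now gives
$$
|\widehat\Phi_{\ell+1}-\widehat\Phi_\ell|\le2B_0\,2^{-\ell/8}\qquad\text{at }\lambda=1,\text{ on the unit polydisc.}
$$
Thus $\widehat\Phi_\ell(\theta,\dots,\theta)$ converges uniformly. Its limits in the two cases define $\mathcal C-\Sigma$ and $\mathcal Q$. The Taylor coefficients converge as well, so step 3 gives the identities in $\mathbb A$.

For estimation, take $\ell=O(\log(2+B_0/\delta))$, so that the number of variables is polynomial. Sample the averages in step 4 from level $\ell$ downwards, using the stopped scheme of Theorem 2.1. The output has modulus at most $B_0$ and arbitrarily small bias. Averaging polynomially many runs completes the proof. ∎

## B Proof of Theorem 3.1

**1. Normalization.** Fix a real $\varphi^0$, and let $\varphi$ be complex with $\|\varphi-\varphi^0\|_\infty\le\varrho$. We suppress the site index where possible. Put
$$
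E=e^{-h/2M},\qquad \omega=\|E(I+\varphi^0\cdot\sigma/M)E\|,
$$
$$
R=E(I+\varphi\cdot\sigma/M)E/\omega,\qquad S_a=E\sigma_aE/\omega .
$$
The matrix $I+\varphi^0\cdot\sigma/M$ has trace $d$, and $\|E^{\pm1}\|\le e^{1/2}$. Hence $\omega\ge e^{-1}$ and $\|S_a\|\le e^2$.

Let $z=\operatorname{Tr}R^M$. At $\varphi=\varphi^0$, the matrix $R$ is Hermitian with norm one. Since $M$ is even, $z(\varphi^0)\ge1$. Moving to $\varphi$ changes $R$ by at most $e^2p\varrho/M$. We can therefore fix $\varrho=\varrho(d)\le1$ so that
$$
\|R^k\|\le2\quad(0\le k\le M),\qquad |z(\varphi)-z(\varphi^0)|\le\tfrac12 .
$$
Define
$$
1+F_i(u)=z_i^{-1}\operatorname{Tr}\prod_{l=1}^M(R_i+M^{-1/2}u_{l,i}\cdot S_i),\qquad \mathcal Z_k=\mathbb E_u\prod_{i\le k}(1+F_i).
$$
Then
$$
\Psi(\varphi)=\mathcal Z_n\prod_i\omega_i^Mz_i . \tag{B.1}
$$

**2. A dyadic network.** We decompose the ordered product over dyadic intervals, as in rough path theory (Lyons, 1998). Let $I$ range over the dyadic subintervals of $[M]=\{1,\dots,M\}$, and let $|I|$ be the fraction of slices in $I$. Let $K$ range over those with at least two slices, and call their halves $K'$ and $K''$. For a subinterval $I'$ of $I$, put $T_{II'}(X)=R^kXR^{k'}$, where $k$ and $k'$ count the slices of $I$ before and after $I'$. This map has norm at most $4$.

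Let $Y_I=\prod_{l\in I}(R+M^{-1/2}u_l\cdot S)-R^{M|I|}$. Then
$$
Y_K=T_{KK'}(Y_{K'})+T_{KK''}(Y_{K''})+Y_{K'}Y_{K''}.
$$
Write $Y_I=\eta|I|^{1/3}y_I$, where $\eta=\eta(d)$ will be small, and take $\varepsilon_0=\eta^3$. Unfolding the linear terms shows that $(y_I)$ solves the following recursion with every $t_K=1$:
$$
y_I=(Bu)_I+\sum_{K\subseteq I}t_KN_{IK}(y_{K'}y_{K''}), \tag{B.2}
$$
where
$$
(Bu)_I=\frac{1}{\eta|I|^{1/3}\sqrt M}\sum_{l\in I}T_{I\{l\}}(u_l\cdot S),\qquad N_{IK}=\frac{\eta\,|K'|^{2/3}}{|I|^{1/3}}\,T_{IK}.
$$
Denote the solution for general $t$ by $y^t(u)$. It is multi-affine in $t$, because $y^t_{K'}$ and $y^t_{K''}$ involve disjoint sets of variables, neither of which contains $t_K$.

We now build a cubic network with $\kappa=d^3$. At each site, its legs are the entries of $d\times d$ matrices $y_I$ and $\hat y_K$.

- An *inner node* $K$ owns $\hat y_K,y_{K'},y_{K''}$ and carries $f_K=\operatorname{Tr}(\hat y_K^{\mathsf T}y_{K'}y_{K''})$.
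- The *root* of site $i$ owns $y_{[M]}$ and carries $f_i=\eta\operatorname{Tr}(y_{[M]})/z_i$. Its variable is called $t_i$.

Set
$$
\Sigma=\Sigma^{\rm in}+B\Gamma B^{\mathsf T}.
$$
Here $B$ has zero rows on the legs $\hat y$. The only nonzero blocks of $\Sigma^{\rm in}$ are $N_{IK}$, in position $(y_I,\hat y_K)$ for $K\subseteq I$ at the same site, and their transposes.

The operator $\exp(\frac12\partial^{\mathsf T}\Sigma^{\rm in}\partial)$ is a product over the inner nodes. Apply its factor for $K$ and set $\hat y_K=0$. This removes $e^{t_Kf_K}$ and translates each $y_I$ with $I\supseteq K$ by $t_KN_{IK}(y_{K'}y_{K''})$. Doing so in decreasing order of $|K|$ reproduces (B.2). Hence, for any shift $u'$,
$$
\mathbb E_{Bu'}[e^f]=\mathbb E_u\prod_i\big\{1+t_if_i\big(y^t(u+u')\big)\big\}. \tag{B.3}
$$

**3. Norm estimates.** The part of $N$ with $|I|=2^{-j}$ and $|K|=2^{-k}$, where $k\ge j$, has norm at most
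$$
4\eta\,2^{-2k/3}2^{j/3}2^{(k-j)/2}=4\eta\,2^{-(j+k)/6}.
$$
The part of $B$ with $|I|=2^{-j}$ has norm $O(\eta^{-1}2^{-j/6})$. Summing over levels and using $\|\Gamma\|\le2\eta^3$ gives $\|\Sigma\|=O(\eta)$. Theorem A.1 therefore applies for small $\eta$.

The block of $B\Gamma B^{\mathsf T}$ between $y_I$ at site $i$ and $y_{I'}$ at site $i'$ has norm at most
$$
O(\eta^{-2})\,\|\Omega_{ii'}\|\,\frac{|I\cap I'|+|I||I'|}{|I|^{1/3}|I'|^{1/3}} . \tag{B.4}
$$
We have $\sum_{i'}\|\Omega_{ii'}\|^2\le4p\varepsilon^2$. We also have the geometric sums
$$
\sum_{I'\subseteq I}|I'|^{4/3}=O(|I|^{4/3}),\qquad \sum_{I'\supseteq I}|I'|^{-2/3}=O(|I|^{-2/3}).
$$
They give $\sum_{I'}(|I\cap I'|+|I||I'|)^2|I'|^{-2/3}=O(|I|^{4/3})$. Combining this with the bound on $N$, summed over $k\ge j$, yields
$$
r_\alpha=O(\eta|I|^{1/3})\qquad\text{for every leg }\alpha\text{ of }y_I .
$$
Thus (A.1) and (B.4) give
$$
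|\mathcal C_{\alpha\alpha'}|=O(\eta|K|^{2/3})\qquad\text{for }\alpha\text{ in }y_{K'}\text{ and }\alpha'\text{ in }y_{K''}. \tag{B.5}
$$
Every entry of $\mathcal C$ is $O(\eta)$.

**4. The mean field.** For a leg $\alpha$ of $v$, define $\mathcal M_\alpha(t,\theta)$ from $t_v\partial_\alpha f_v$ by replacing each product $\xi_{\alpha'}\xi_{\alpha''}$ with $\theta_{\alpha'}\theta_{\alpha''}+\mathcal C_{\alpha'\alpha''}(t,\theta)$. Let $\|\theta\|_*$ be the maximum of $|\theta_\alpha|/|I|^{1/3}$ over the legs of the $y_I$ and of $|\theta_\alpha|$ over the legs of the $\hat y_K$.

Suppose $\|t\|_\infty<9$ and $\|\theta\|_*<1$. Then $\mathcal M_\alpha=O(1)$ for every leg. By (B.5), $\mathcal M_\alpha=O(|K|^{2/3})$ for the legs of $\hat y_K$. The entries of $\Sigma^{\rm in}\mathcal M$ on $y_I$ and on $\hat y_K$ are therefore bounded, respectively, by
$$
O(\eta)|I|^{-1/3}\sum_{K\subseteq I}|K|^{4/3}=O(\eta|I|),\qquad O(\eta)|K|^{2/3}\sum_{I\supseteq K}|I|^{-1/3}=O(\eta).
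$$
For small $\eta$, the map $\theta\mapsto\Sigma^{\rm in}\mathcal M(t,\theta)$ sends the open unit ball of $\|\cdot\|_*$ into the ball of radius $1/4$. By Cauchy's estimate, it is a $\frac13$-contraction on that smaller ball. Iterating from $0$ gives a holomorphic solution
$$
\theta^*(t)=\Sigma^{\rm in}\mathcal M(t,\theta^*(t)),\qquad \|\theta^*\|_*\le\tfrac14,\qquad\theta^*(0)=0 . \tag{B.6}
$$
This solution is estimable. Indeed, $\mathcal M$ is estimable, the weights in $\|\cdot\|_*$ are at least $M^{-1/3}$, and the contraction keeps the accumulated error proportional to the error of one step.

We next relate $\theta^*$ to the spin system. Let $\mathbb B\subseteq\mathbb A$ be spanned by the monomials that contain $t_i$ whenever they contain an inner variable of site $i$. This is a subalgebra. Setting all inner variables to $1$ defines an algebra homomorphism $\pi$ on $\mathbb B$, because two such monomials that share an inner variable also share a root variable.

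By (B.3), $\mathcal P(u')=\log\mathbb E_{Bu'}[e^f]$ is a polynomial in $u'$ with coefficients in $\mathbb B\cap\mathfrak m$, and
$$
\pi\mathcal P(u')=\log\mathbb E_u\prod_i\{1+t_iF_i(u+u')\}.
$$
The traces $F_i$ and the law of $u$ are invariant under cyclic shifts of time. Hence $\nabla\pi\mathcal P(0)$ is constant in time, so $\Gamma\nabla\pi\mathcal P(0)=0$.

Iterate $u'\leftarrow-\Gamma\nabla\mathcal P(u')$ from $0$. By nilpotency, the iteration reaches a fixed point $u^*$ with entries in $\mathbb B\cap\mathfrak m$. By the previous paragraph, $\pi$ maps every iterate to $0$. Thus $\pi u^*=0$.

Take $c=Bu^*$, $\theta=\langle\xi\rangle_c$ and $m=\langle\nabla f\rangle_c$. Then $B^{\mathsf T}m=\nabla\mathcal P(u^*)$. Gaussian integration by parts and Theorem A.1 give
$$
\theta=c+\Sigma m=B\{u^*+\Gamma\nabla\mathcal P(u^*)\}+\Sigma^{\rm in}m=\Sigma^{\rm in}\mathcal M(t,\theta).
$$
Every entry of $\mathcal M$ has a factor $t_v$, so this equation has only one solution with entries in $\mathfrak m$. By (B.6), $\theta=\theta^*(t)$ in $\mathbb A$. Since $f_i$ is linear,
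$$
(t_i\partial_{t_i}\mathcal P)(u^*)=t_i\langle f_i\rangle_c=t_if_i(\theta^*(t)).
$$

Let $P=\pi\mathcal P(0)$, regarded as a multi-affine polynomial in $n$ complex variables $x$. Apply $\pi$ to the last display. It shows that $\partial_iP(x)$ is the multi-affine part of $f_i(\theta^*(t))$, evaluated with $t_i=0$, with $t_j=x_j$ at the other roots, and with all inner variables equal to $1$. Lemma 2.1 with radius $8$ now shows that $\partial_iP$ is estimable and that, for small $\eta$,
$$
|\partial_iP(x)|\le d\eta\le\tfrac18\qquad(\|x\|_\infty\le4). \tag{B.7}
$$

**5. A Gibbs sampler on circles.** We show by induction on $k$ that
$$
\mathcal Z_k\ne0,\qquad |\mathcal Z_{k+1}/\mathcal Z_k-1|\le\tfrac18, \tag{B.8}
$$
and that this ratio is estimable. Set $x_{k+1}=\dots=x_n=0$. For $g$ holomorphic near the closed polydisc of radius $4$, put
$$
\mathcal L_k(g)=\Big[\prod_{j\le k}(1+\partial_j)\,(ge^P)\Big]_{x=0}.
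$$
The multi-affine part of $e^P$ is $\mathbb E_u\prod_i(1+x_iF_i)$. Hence $\mathcal Z_k=\mathcal L_k(1)$ and $\mathcal Z_{k+1}=\mathcal L_k(1+\partial_{k+1}P)$.

For $|\lambda|\le4$ and $j\le k$, define
$$
E_j^\lambda g=\Big[g+\frac{\partial_jg}{1+\lambda\partial_jP}\Big]_{x_j=0},\qquad \mathcal S_\lambda=E_1^\lambda\cdots E_k^\lambda .
$$
By (B.7), $|1+\lambda\partial_jP|^{-1}\le2$. By Lemma 2.1, $E_j^\lambda$ is then an average over a new value of $x_j$ on the circle of radius $4$. Direct substitution gives $\mathcal L_k(E_j^1g)=\mathcal L_k(g)$.

The operator $\mathcal S_0$ maps every function to a constant, and every $\mathcal S_\lambda$ fixes constants. By induction on $r$, the difference $\mathcal S_\lambda^rg(x)-\mathcal S_\lambda^rg(0)$ vanishes to order $r$ at $\lambda=0$. The Schwarz lemma bounds it by $2\cdot4^{-r}\sup|g|$ at $\lambda=1$. Since $\mathcal L_k$ is continuous in the supremum norm and $\mathcal Z_k\ne0$,
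$$
\mathcal L_k(g)/\mathcal Z_k=\lim_{r\to\infty}\mathcal S_1^rg(0). \tag{B.9}
$$
The limit has modulus at most $\sup|g|$, and the error at step $r$ is at most $2\cdot4^{-r}\sup|g|$. Taking $g=\partial_{k+1}P$ proves the bound in (B.8), which also gives $\mathcal Z_{k+1}\neq0$.

The number $\mathcal S_1^rg(0)$ is the mean of $g$ after $r$ sweeps of a Markov chain started at $0$. An error $\delta'$ in $\partial_jP$ changes one update by $O(\delta')$ in total variation. Thus (B.9) is estimable whenever $g$ is, in time that is also polynomial in $\sup|g|$.

**6. Conclusion.** Take $\varphi=\varphi^0$. All the matrix factors are Hermitian, so reversing time conjugates each $F_i$. It also preserves the law of $u$. Hence every $\mathcal Z_k$ is real. By (B.1) and (B.8), $\Psi(\varphi^0)$ is positive and its logarithm is estimable.

Now let $\varphi$ vary in the polydisc of radius $\varrho$ about $\varphi^0$, and order the sites so that $i$ is last. Up to a term that does not depend on $\varphi_i$, the function $\log\Psi$ equals
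$$
\log\{z_i(\varphi)/z_i(\varphi^0)\}+\log(\mathcal Z_n/\mathcal Z_{n-1}).
$$
This is holomorphic, with modulus at most $\log2+\log(8/7)<1$. Cauchy's estimate gives $|\partial_{ia}\log\Psi|\le2/\varrho$ on the polydisc of radius $\varrho/2$. A second application, along arbitrary directions of unit $\ell_\infty$ norm, gives
$$
\sum_{j,a'}|\partial_{ja'}\partial_{ia}\log\Psi(\varphi^0)|\le4/\varrho^2 .
$$
The spectral norm of a symmetric matrix is at most its largest absolute row sum. The theorem follows with $C_0=4/\varrho^2$. ∎

## C Proof of Theorem 4.1

Expand $O$ in matrix units. This gives at most $d^{2k}$ terms, so we may assume that $O=\bigotimes_{i\in S}O_i$ with $\|O_i\|\le1$, and that $S$ consists of the last $k$ sites. A perturbation $V$ of the Hamiltonian changes a thermal expectation by at most $2\|O\|\|V\|$. By (2.2), it is enough to estimate
$$
\operatorname{Tr}(OT^M)/Z_M=\mathbb E_{\nu_1}A(\Omega^{1/2}g),
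$$
where, in the notation of Appendix B,
$$
A(\varphi)=\frac1{\mathcal Z_n}\,\mathbb E_u\Big[q\big(y^{\mathbf 1}(u)\big)\prod_{i\notin S}(1+F_i)\Big],\qquad q(y)=\prod_{i\in S}\frac{\operatorname{Tr}\{O_i(R_i^M+\eta\,y_{i,[M]})\}}{z_i}.
$$
The polynomial $q$ is multi-affine, and it is bounded by $e^{O(k)}$ on the polydisc of radius $3$.

Set $t_i=0$ for $i\in S$. Then $u^*$ contains no variable from the sites in $S$. The argument for (B.3) gives
$$
\langle q\rangle_{Bu^*}=e^{-\mathcal P(u^*)}\,\mathbb E_u\Big[q\big(y^t(u+u^*)\big)\prod_{i\notin S}\big\{1+t_if_i\big(y^t(u+u^*)\big)\big\}\Big].
$$
The inner variables of $S$ occur only through $q(y^t)$, which is multi-affine in them. Set them to $1$ and apply $\pi$. We obtain a multi-affine polynomial $g_O$ in the remaining root variables, which satisfies
$$
g_Oe^P=\mathbb E_u\Big[q\big(y^{\mathbf 1}(u)\big)\prod_{i\notin S}(1+t_iF_i)\Big]\qquad\text{modulo }t_i^2=0 .
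$$

By Theorem A.1, $g_O$ is the multi-affine part of $\mathcal Q(t,\theta^*(t))$, with the roots of $S$ set to $0$ and all inner variables set to $1$. By Lemma 2.1, it is estimable and bounded by $e^{O(k)}$ on the polydisc of radius $4$. Moreover,
$$
A(\varphi)=\frac{\mathcal L_{n-k}(g_O)}{\mathcal Z_{n-k}}\cdot\frac{\mathcal Z_{n-k}}{\mathcal Z_n}.
$$
By (B.8) and (B.9), $A$ is estimable and $|A|\le e^{O(k)}$. This bound holds on a polydisc of radius $\varrho$ about every real point, so $A$ is $e^{O(k)}$-Lipschitz on $\mathbb R^{np}$. Averaging it over the Langevin samples from the proof of Theorem 3.2 completes the proof. ∎
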